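\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Metric Noetherianity of polynomial functors}
\author{Claude}
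\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Draisma, membership of a closed subset of a polynomial
functor can be decided on linear images of bounded dimension. We prove
that, over the complex numbers, the same is true of the {\em distance}
to the subset: a random linear map to a space of bounded dimension
preserves that distance up to a factor arbitrarily close to one. This
yields \L ojasiewicz inequalities whose constants do not depend on the
dimension. It also shows that every Zariski-closed property of
$\ell$-partite pure quantum states that is preserved by local linear
maps can be tested, with perfect completeness, from $O(\epsilon^{-2})$
copies, whatever the local dimensions. This dependence on $\epsilon$
is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Two lines of work say that large tensors can be understood through
small ones. The first is algebraic. Draisma's Noetherianity theorem
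\cite{Draisma} implies that any variety of tensors that is stable under
linear maps is determined in one fixed dimension. The theorem covers
all such varieties, but it only concerns exact membership. The second
line is analytic. The distance from a matrix to the matrices of rank
$r$ can be read off from a random sketch of bounded size \cite{AN}, and
a quantum state that is far from all product states can be recognised
from a bounded number of copies \cite{HM}. These results tolerate
errors, but each concerns a particular variety. Here we prove that the
analytic statements hold in the full generality of the algebraic one.

\subsection{Polynomial functors and sketches}

The letters $U,V$ denote finite-dimensional complex vector spaces with
a Hermitian inner product. A polynomial functor $P$ of degree at most
$d$ over $\CC$ is a subfunctor of
\[ V \mapsto V^{\otimes d_1} \oplus \cdots \oplus V^{\otimes d_k},
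\qquad 0 \leq d_i \leq d, \]
for suitable $d_i$. We always take $d \geq 1$, fix such an embedding,
and give $P(V)$ the induced Hermitian norm. For a linear map
$\varphi:V \to U$ and a tensor, or tuple of tensors, $p$ over $V$ we
write $\varphi p$ for the result of applying $\varphi$ in all tensor
factors. A {\em closed subset} $X \subseteq P$ consists of
Zariski-closed subsets $X(V) \subseteq P(V)$ such that $\varphi X(V)
\subseteq X(U)$ for every linear map $\varphi:V \to U$. Examples are
the closures of the sets of tensors of bounded rank, slice rank, or
partition rank, and of the set of forms of bounded strength.

A {\em sketch} is a random linear map $g:V \to \CC^n$ whose matrix in
orthonormal bases has independent, centred, circularly symmetric
complex Gaussian entries with $\EE |g_{ij}|^2=1/n$. Its distribution
does not depend on the orthonormal bases.

\subsection{Equations}

Let $x_1,\ldots,x_k$ be variables that stand for tensors of orders
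$d_1,\ldots,d_k$. A {\em tensor monomial} of degree $l$ and order $e$
is an expression $\sigma(x_{i_1} \otimes \cdots \otimes x_{i_l})$,
where $e=d_{i_1}+\cdots+d_{i_l}$ and $\sigma \in \fS_e$ permutes the
tensor factors. A {\em tensor polynomial} is a linear combination of
tensor monomials of the same order. Any tensor polynomial $F$ satisfies
$F(\varphi p)=\varphi F(p)$. We say that a closed subset is {\em
defined in degree $D$} if, inside the ambient sum of tensor powers, it
is the common zero set of tensor polynomials of degree at most $D$.

Draisma's theorem \cite[Theorem 1]{Draisma} states that every
descending chain of closed subsets of $P$ stabilises. It implies that
every closed subset is defined in some finite degree; see
Lemma~\ref{lm:Equations}.

\subsection{The main theorem}

Throughout the paper, $c:=1/(300d)$.

\begin{theorem} \label{thm:Main}
Let $X$ be a nonempty closed subset of a polynomial functor $P$ of
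degree at most $d$ over $\CC$. There is an $n_0$ such that for all $n
\geq n_0$, all $V$, and all $p \in P(V)$, a sketch $g:V \to \CC^n$
satisfies
\[ (1-n^{-c}) \dist(p,X(V)) \leq \dist(gp,X(\CC^n)) \leq
(1+n^{-c}) \dist(p,X(V)) \]
with probability at least $1-\exp(-n^c)$.
\end{theorem}

The upper bound is easy, and the content is the lower bound. The
threshold $n_0$ does not depend on $V$, and the error is relative, so
the theorem also applies when $p$ is arbitrarily close to the
singularities of $X(V)$. For fixed $X$, it reduces the computation of
$\dist(p,X(V))$ up to a factor $1 \pm \eta$ to a linear map followed
by a problem of size polynomial in $1/\eta$. We have not tried to
optimise $c$.

\subsection{A relative version}

What we prove is a statement about the smallest solution of an
arbitrary system of equations with parameters. For a closed subset $Z
\subseteq P \oplus Q$ and $p \in P(V)$ set
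\[ \mu_Z(p):=\min\{\|q\| \mid (p,q) \in Z(V)\} \in [0,\infty], \]
where the minimum of the empty set is $\infty$.

\begin{theorem} \label{thm:Relative}
Let $P,Q$ be polynomial functors of degree at most $d$ over $\CC$, and
let $D \geq 1$. There is an $n_0=n_0(P,Q,D)$ such that for all closed
$Z \subseteq P \oplus Q$ defined in degree $D$, all $n \geq n_0$, all
$V$, and all $p \in P(V)$, a sketch $g:V \to \CC^n$ satisfies
\[ (1-n^{-c})\, \mu_Z(p) \leq \mu_Z(gp) \leq (1+n^{-c})\, \mu_Z(p) \]
with probability at least $1-\exp(-n^c)$.
\end{theorem}

Theorem~\ref{thm:Main} is the case $Z=\{(p,q) \in P \oplus P \mid p+q
\in X\}$. Note that $n_0$ does not depend on the coefficients of the
equations.

We now derive several consequences. Their proofs also use that a sketch
nearly preserves the norm of any fixed tensor, which is
Lemma~\ref{lm:Sketch}.

\subsection{\L ojasiewicz inequalities}

An approximate solution of a system of tensor polynomials is close to
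an exact solution, uniformly in the dimension.

\begin{corollary} \label{cor:Loj}
Let $F$ be a finite tuple of tensor polynomials whose zero set $X
\subseteq P$ is nonempty. There are $C,N$ such that
\[ \dist(p,X(V))^N \leq C\|F(p)\| \]
for all $V$ and all $p \in P(V)$ with $\|p\| \leq 1$.
\end{corollary}

\begin{proof}
Fix a large $n$. For every $p$ some $g:V \to \CC^n$ satisfies $\|gp\|
\leq 2$, $\|F(gp)\|=\|gF(p)\| \leq 2\|F(p)\|$, and $\dist(p,X(V)) \leq
2\dist(gp,X(\CC^n))$. Now use the classical \L ojasiewicz inequality
\cite[\S 2.6]{BCR} on the ball of radius $2$ in $P(\CC^n)$.
\end{proof}

\subsection{Approximate decompositions}

A tensor of border rank $r$ is a limit of tensors of rank $r$, but the
terms in their decompositions may diverge. The same happens for
strength and partition rank. The rate of divergence does not depend on
the dimension.

\begin{corollary} \label{cor:Border}
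Let $\alpha:Q \to P$ be given by tensor polynomials, and let $X(V)$ be
the closure of $\alpha(Q(V))$. There are $C,N$ such that for all $V$,
all $p \in X(V)$ with $\|p\| \leq 1$, and all $\epsilon \in (0,1]$ there
is a $q \in Q(V)$ with $\|\alpha(q)-p\| \leq \epsilon$ and $\|q\| \leq
C\epsilon^{-N}$.
\end{corollary}

\begin{proof}
For $M,\epsilon>0$ let $Z \subseteq P \oplus (Q \oplus P)$ consist of
the triples $(p,q,y)$ with $\alpha(Mq)=p+\epsilon y$. All these sets
are defined in one degree, so we can fix one large $n$ for which
Theorem~\ref{thm:Relative} applies to all of them. By compactness there
is a least $M=M(\epsilon) \geq 1$ such that every point of $X(\CC^n)$
of norm at most $2$ is within $\epsilon$ of the image under $\alpha$ of
the closed ball of radius $M$. The function $M(\epsilon)$ is monotone
and semialgebraic, hence $O(\epsilon^{-N})$ for some $N$. For this $M$
and a suitable $g$ we have $\mu_Z(p) \leq \frac{4}{3}\mu_Z(gp) \leq
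\frac{4}{3}\sqrt{2}<2$. So some $q$ of norm at most $2M$ satisfies
$\|\alpha(q)-p\| \leq 2\epsilon$.
\end{proof}

\subsection{Equations that certify the distance}

The distance to $X$ is witnessed, up to a constant factor, by a single
equation of bounded degree.

\begin{corollary} \label{cor:Witness}
Let $X \subseteq P$ be closed and nonempty. There are $C,D$ such that
for all $V$ and all $p \in P(V)$ with $t:=\dist(p,X(V))>0$ there is a
polynomial $f$ that vanishes on $X(V)$ and satisfies
\[ f(p+u)=1+\sum_{k=1}^D f_k(u^{\otimes k}), \]
where $f_k$ is a linear function on $P(V)^{\otimes k}$ of norm at most
$Ct^{-k}$.
\end{corollary}

\begin{proof}
Fix an $n$ such that the event $G$ that $\dist(gp,X(\CC^n)) \geq t/2$
always has probability at least $1/2$. For the single variety
$X(\CC^n)$ the assertion is Lemma~\ref{lm:Chow} below. So for $g \in G$
there is a polynomial $f^g$ of bounded degree $D$ that vanishes on
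$X(\CC^n)$, takes the value $1$ at $gp$, and has Taylor coefficients
$f^g_k$ at $gp$ of norm $O(t^{-k})$. Minimising $\sum_k
t^{2k}\|f^g_k\|^2$ makes the choice measurable. Let $f(x)$ be the
expectation of $f^g(gx)$ conditional on $G$. Then $f$ vanishes on
$X(V)$ and $f(p)=1$. For $\omega \in P(V)^{\otimes k}$,
Lemma~\ref{lm:Sketch}(1) gives
\[ |f_k(\omega)| = \bigl|\EE[f_k^g(g\omega) \mid G]\bigr| \leq
O(t^{-k})\, \EE\|g\omega\| \leq O(t^{-k}) \sqrt{(dk)!}\, \|\omega\|.
\qedhere \]
\end{proof}

\subsection{Testing quantum states}

Assume that $X \subseteq P$ is closed, nonempty, and stable under scalar
multiplication. For a unit vector $\psi \in P(V)$ let $a_m(\psi)$ be
the squared norm of the orthogonal projection of $\psi^{\otimes m}$ onto
\[ H_m:=\operatorname{span}\{x^{\otimes m} \mid x \in X(V)\}. \]
This is the probability that $m$ copies of the pure state $\psi$ pass
the projective measurement onto $H_m$. States in $X(V)$ always pass.

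\begin{corollary} \label{cor:Test}
There is a $C$, depending only on $X$, such that for all $V$, all $m
\geq 1$, and all unit vectors $\psi \in P(V)$ we have
\[ (1-\epsilon^2)^m \leq a_m(\psi) \leq 2\exp(-m\epsilon^2/C),
\qquad \text{where } \epsilon:=\dist(\psi,X(V)). \]
The same holds for nonempty Zariski-closed subsets $X(V_1,\ldots,V_\ell)
\subseteq V_1 \otimes \cdots \otimes V_\ell$ that are preserved by all
tensor products of linear maps.
\end{corollary}

\begin{proof}
If $\epsilon<1$, then some unit vector $x \in X(V)$ has $|\la \psi,x
\ra|^2=1-\epsilon^2$. This gives the lower bound.

For the upper bound assume that $\epsilon>0$, and take $f$ from
Corollary~\ref{cor:Witness} for the point $\psi$. For $m \geq D$, the
form of degree $m$ given by
\[ \lambda \psi + u \mapsto \lambda^m+\sum_{k=1}^D \lambda^{m-k}
f_k(u^{\otimes k}) \qquad (\lambda \in \CC,\ u \perp \psi) \]
is the sum of the homogeneous parts of $f$ multiplied by powers of
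$\lambda$. Since $X(V)$ is a cone, this form vanishes on $X(V)$. It
therefore defines a linear function $\tilde f$ on the symmetric tensors
in $P(V)^{\otimes m}$ that kills $H_m$ and maps $\psi^{\otimes m}$ to
$1$. The symmetric tensors decompose orthogonally according to the
number $k$ of factors in $\psi^\perp$. The $k$-th component of
$(\psi+u)^{\otimes m}$ is an orthogonal sum of $\binom{m}{k}$ copies of
$u^{\otimes k}$, and hence
\[ \|\tilde f\|^2 \leq 1+\sum_{k=1}^D \binom{m}{k}^{-1} \|f_k\|^2 .\]
This is at most $2$ for some $m=m_0=O(\epsilon^{-2})$. Then
$1-a_{m_0}(\psi) \geq \|\tilde f\|^{-2} \geq 1/2$. Finally, $H_{m+m'}
\subseteq H_m \otimes H_{m'}$ implies $a_{m+m'} \leq a_m a_{m'}$, so
that $a_m(\psi) \leq 2^{-\lfloor m/m_0 \rfloor}$.

For the last statement, embed all $V_i$ isometrically in one space $V$
and consider the closed subset $V \mapsto X(V,\ldots,V)$ of $V^{\otimes
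\ell}$. The orthogonal projection onto $V_1 \otimes \cdots \otimes
V_\ell$ maps $X(V,\ldots,V)$ onto its subset $X(V_1,\ldots,V_\ell)$.
So the embedding changes neither $\epsilon$ nor $a_m(\psi)$.
\end{proof}

If $X(V) \neq \{0\}$, then $\epsilon$ is the trace distance from $\psi$
to the nearest state in $X(V)$. Thus $O(\epsilon^{-2})$ copies suffice
to tell states in $X$ from states that are $\epsilon$-far from $X$, in
any dimension. Unless $X$ is $\{0\}$ or $P$, this is optimal, because
distinguishing two given pure states at trace distance $\epsilon$
already takes $\Omega(\epsilon^{-2})$ copies.

\subsection{Related work}

For $P(V)=V$ and $X=\{0\}$, Theorem~\ref{thm:Main} is a weak form of the
Johnson--Lindenstrauss lemma \cite{JL}. Sketches that preserve the error
of low-rank approximation are known for matrices \cite{AN} and for
tensor rank \cite{SWZ}. Dimension-free quantum tests are known for
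product states \cite{HM}, bounded rank \cite{OW}, matrix product states
\cite{SW}, and tree tensor network states \cite{LL}. Those papers give
explicit bounds in terms of the rank, which we do not. The varieties
treated there consist of tensors with flattenings of bounded rank. A
general closed subset has no such property: already tensors of order
three and slice rank three can have all flattenings of full rank. We
are not aware of an earlier result of either kind for arbitrary closed
subsets.

On the algebraic side, Bik--Draisma--Eggermont--Snowden prove a
Chevalley theorem for polynomial functors \cite{BDES1} and a uniform
bound on the pole orders needed to reach the closure of an image
\cite{BDES2}. Theorem~\ref{thm:Relative} and Corollary~\ref{cor:Border}
are metric counterparts of these. Exact properties of tensors over
finite fields are treated in \cite{BDR}, and the behaviour of ranks
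under random coordinate restrictions in \cite{BC}. The sources of the
ideas in the proof are discussed in \S\ref{ssec:Comments}.

\section{Proof of the main theorem}

\subsection{Overview of the proof}

Suppose that the equations of $Z$ have a small solution $(gp,q)$ over
$\CC^n$. We have to produce a solution over $V$ that is hardly larger.
In general no linear map $\CC^n \to V$ sends $gp$ back to $p$. We
construct instead a homomorphism of algebras of tensors that does. Such
a homomorphism preserves all equations exactly, so the task is to
control what it does to the norm of $q$.

There are two ingredients. The analytic one, in \S\ref{ssec:Back},
provides linear maps from tensors over $\CC^n$ to tensors over $V$ that
do not increase the norm of a given expression, up to a small {\em
additive} error. It requires the expression to have boundedly many
terms of bounded size. The algebraic one, in \S\ref{ssec:Arrays},
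writes $q$, rescaled to norm at most $1$, as an expression of this kind.
The expression involves tensors derived from $gp$, and further tensors
that satisfy no relations and may therefore be sent anywhere. To turn
``bounded'' into an algebraic notion we pass to an ultraproduct of
counterexamples, where the bounded numbers form a valuation ring. The
link between the two ingredients is evaluation at Gaussian covectors,
discussed in \S\ref{ssec:Evaluation}.

\begin{example} \label{ex:Running}
Let $X \subseteq V \otimes V$ consist of the tensors of rank at most
$1$. Take orthonormal vectors $v,e_1,\ldots,e_N$ with $N$ much larger
than $n$, and set
\[ \omega:=N^{-1/2}\sum_i e_i \otimes e_i, \qquad p:=v \otimes
v+t\omega \qquad (0<t<1). \]
Then $\dist(p,X(V))=t$. Since $p$ has rank $N+1$, it is not the image of
$gp$ under a linear map $\CC^n \to V$. Moreover, an additive error is
fatal when $t$ is tiny, so we need access to the scale $t$. Evaluation
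provides it: for a Gaussian covector $u$ and small $t$, the Schur
complement
\[ p-p(\cdot,u) \otimes p(u,\cdot)/p(u,u) \]
typically has norm of order $t$. After division by $t$ it is a bounded
tensor derived from $p$. \hfill $\clubsuit$
\end{example}

\subsection{Two lemmas on equations}

\begin{lemma} \label{lm:Equations}
Every closed subset $X$ of $V^{\otimes d_1} \oplus \cdots \oplus
V^{\otimes d_k}$ is the common zero set of finitely many tensor
polynomials.
\end{lemma}

\begin{proof}
By Draisma's theorem it suffices to find, for $p \notin X(\CC^m)$, a
tensor polynomial that vanishes on $X$ but not at $p$. The ideal of
$X(\CC^m)$ is stable under diagonal matrices, so it contains a weight
vector $f$ with $f(p) \neq 0$. Say that the index $i$ occurs $a_i$ times
in each monomial of $f$. Then $f$ is the coordinate with index
$(1^{a_1},\ldots,m^{a_m})$ of a tensor polynomial $F$, which we may
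average over $\fS_{a_1} \times \cdots \times \fS_{a_m}$. For $x \in
X(V)$ and $\varphi=(\varphi_1,\ldots,\varphi_m):V \to \CC^m$, the value
of $F(x)$ on $\varphi_1^{\otimes a_1} \otimes \cdots \otimes
\varphi_m^{\otimes a_m}$ is $f(\varphi x)=0$. Hence $F(x)=0$, whereas
$F(p) \neq 0$.
\end{proof}

The next lemma is needed only for Corollary~\ref{cor:Witness}.

\begin{lemma} \label{lm:Chow}
Let $Y \subsetneq \CC^M$ be Zariski-closed. There are $C,D$ such that
for all $y \in \CC^M$ and $0<t \leq \dist(y,Y)$ some polynomial $f$ of
degree at most $D$ vanishes on $Y$, has $f(y)=1$, and is such that all
coefficients of $u \mapsto f(y+tu)$ have absolute value at most $C$.
\end{lemma}

\begin{proof}
By taking products we may assume that $Y$ is irreducible, say of
dimension $s$ and degree $D$. We use the following standard facts
\cite[Chapter 4]{GKZ}, \cite{Chirka}. The effective cycles $\Gamma$ of
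dimension $s$ and degree $D$ in $\PP^M$ form a compact space, on which
the support varies continuously. The Chow form $\mathrm{Ch}_\Gamma$ has
degree $D$ in Pl\"ucker coordinates, and it vanishes precisely on the
$(M-s-1)$-planes that meet the support.

So the cycles whose support misses the open unit ball of $\CC^M$ form a
compact set. It contains the projective closures of all the varieties
$t^{-1}(Y-y)$. For $\Gamma$ in this set, a general $(M-s-1)$-plane
through the origin misses the support; write it as $(1,0) \wedge
\Lambda$. For $\Gamma'$ near $\Gamma$ the polynomial
\[ u \mapsto \mathrm{Ch}_{\Gamma'}((1,u) \wedge \Lambda)\,/\,
\mathrm{Ch}_{\Gamma'}((1,0) \wedge \Lambda) \]
vanishes on the support of $\Gamma'$, equals $1$ at the origin, and has
bounded coefficients. Finitely many such neighbourhoods cover the
compact set.
\end{proof}

\subsection{Sketching a fixed tensor}

\begin{lemma} \label{lm:Sketch}
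Let $e \geq 1$, let $a,b \in V^{\otimes e}$, and let $g:V \to \CC^n$ be
a sketch.
\begin{enumerate}
\item We have $\EE\|ga\|^2 \leq e!\, \|a\|^2$.
\item There is a $c_e>0$, depending only on $e$, such that for $n$ large
in terms of $e$ the inequality
\[ |\la ga,gb \ra - \la a,b \ra| \leq n^{-1/4} \|a\| \|b\| \]
fails with probability at most $\exp(-c_e n^{1/(4e)})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Wick's formula gives $\EE (g^*g)^{\otimes e}=\sum_{\sigma \in \fS_e}
n^{\operatorname{cyc}(\sigma)-e} \sigma$, where
$\operatorname{cyc}(\sigma)$ is the number of cycles. This proves (1).
For (2) let $a,b$ be unit vectors. The formula yields $\EE\la ga,gb
\ra=\la a,b\ra+O(1/n)$. Applied in order $2e$ to $a \otimes b$ and $b
\otimes a$, it yields $\EE|\la ga,gb \ra|^2=|\la a,b \ra|^2+O(1/n)$.
Hence $\xi:=\la ga,gb \ra-\la a,b \ra$ has $L^2$-norm $O(n^{-1/2})$.
Now $\xi$ is a polynomial of degree at most $2e$ in real Gaussian
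variables, so hypercontractivity \cite[Chapter 5]{Janson} gives
$\|\xi\|_{L^s} \leq (s-1)^e \|\xi\|_{L^2}$ for $s \geq 2$. Apply
Markov's inequality to $|\xi|^s$ with $s=c_e n^{1/(4e)}$ and $c_e$
small.
\end{proof}

If the inequality in (2) holds for all pairs from an orthonormal basis
of a subspace $E \subseteq V^{\otimes e}$, then
\begin{equation} \label{eq:Iso} \tag{$*$}
\bigl|\|ga\|^2-\|a\|^2\bigr| \leq n^{-1/4} (\dim E) \|a\|^2
\quad \text{for all } a \in E.
\end{equation}

\subsection{An approximate way back} \label{ssec:Back}

Let $r \geq 1$, and let $A=(A_1,\ldots,A_d)$ consist of $\fS_e$-stable
subspaces $A_e \subseteq V^{\otimes e}$ of dimension at most $r$. An
{\em $r$-bounded expression} over $U$ is a pair $(\Phi,b)$ in which
\begin{itemize}
\item $b$ is a tuple of at most $r$ tensors over $U$, of orders in
$\{1,\ldots,d\}$ and of norms at most $r$; and
\item $\Phi$ is a tuple of at most $r$ tensor polynomials in $b$, of
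orders at most $d$ and with coefficients of absolute value at most $r$.
\end{itemize}
Call a linear map $g:V \to U$ {\em $(A,r,\eta)$-reversible} if for every
$r$-bounded expression $(\Phi,b)$ over $U$ there are $\fS_e$-equivariant
linear maps $\pi:U^{\otimes e} \to V^{\otimes e}$, for $e=1,\ldots,d$,
such that
\[ \pi(ga)=a \ \text{ for all } a \in A_e, \qquad
\|\Phi(\pi b)\| \leq \|\Phi(b)\|+\eta. \]
The maps $\pi$ may depend on $(\Phi,b)$, and they need not come from a
map $U \to V$.

\begin{proposition} \label{prop:Back}
There is a $C=C(d,r)$ such that, for $n$ large in terms of $d$ and $r$
and for any $V$ and $A$, a sketch $g:V \to \CC^n$ is
$(A,r,Cn^{-1/(200d)})$-reversible with probability at least
$1-\exp(-n^{1/(9d)})$.
\end{proposition}

\begin{proof}
Set $\delta:=n^{-1/(100d)}$ and $L:=\lceil \delta^{-2} \rceil$. Implied
constants depend only on $d$ and $r$.

Before drawing $g$, we construct a rooted tree of depth $L$. Its
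vertices are labelled by tuples $E=(E_1,\ldots,E_d)$ of $\fS_e$-stable
subspaces $E_e \subseteq V^{\otimes e}$, and the root is labelled by
$A$. At a vertex $E$, consider the pairs $(\Phi',b')$ that are like
$r$-bounded expressions, except that the entries of $b'$ lie in $E$ and
have norm at most $2r$. There are $O(1)$ choices for the orders
involved and $O(1)$ monomials. So these pairs admit a $\delta$-net, with
respect to the coefficients of $\Phi'$ and the entries of $b'$, of
cardinality $\exp(O((1+\dim E)\log n))$.

Each point $(\Phi',b')$ of the net determines a child of $E$, as
follows. Let $y$ be a component of $\Phi'(b')$, of order $e \geq 1$, and
let $I \subseteq \{1,\ldots,e\}$ be nonempty. Regard $y$ as a matrix in
$V^{\otimes I} \otimes V^{\otimes I^c}$. Splitting off the singular
values that are at least $\delta^2$, we write
\[ y=\sum_{s} u_s \otimes v_s + \rho_{y,I}, \]
where the sum has $O(\delta^{-4})$ terms and $\rho_{y,I}$ has norm
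$O(1)$ and operator norm at most $\delta^2$. The child is spanned by $E$
and all permutations of the $u_s$, for all $y$ and $I$. Thus all
vertices have dimension $O(\delta^{-6})$, and there are
$\exp(O(\delta^{-8}\log n))$ of them.

Let $\tau_I$ be the permutation that swaps the two copies of the
factors $I$ in $\rho \otimes \rho$. Then $\la \rho \otimes
\rho,\tau_I(\rho \otimes \rho)\ra$ is the sum of the fourth powers of
the singular values of the matrix $\rho$. For $\rho=\rho_{y,I}$ this sum
is $O(\delta^4)$. We apply Lemma~\ref{lm:Sketch}(2) to all these pairs,
to all pairs $(y,y)$, and to all pairs from orthonormal bases of the
spaces $E_e$. The orders involved are at most $2d$, and $8/100<1/9<1/8$.
So by the union bound, with the stated probability the following hold
throughout the tree:
\begin{enumerate}
\item[(a)] $\frac{1}{2}\|a\| \leq \|ga\| \leq 2\|a\|$ for all $a \in
E_e$, by \eqref{eq:Iso};
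\item[(b)] $\|gy\|=\|y\|+O(\delta)$ for all $y$; and
\item[(c)] every matrix $g\rho_{y,I}$ has operator norm $O(\delta)$.
\end{enumerate}

Now let $(\Phi,b)$ be an $r$-bounded expression over $\CC^n$. We follow
a path $A=E^0 \subseteq E^1 \subseteq \cdots \subseteq E^L$ in the tree.
Given $E^i$, let $\Pi_i$ be the orthogonal projection onto $gE^i$, in
each order, and set $\pi_i:=(g|_{E^i})^{-1} \circ \Pi_i$. By (a), this
map is well-defined and has norm at most $2$. It is equivariant, and it
inverts $g$ on $A$. Let $E^{i+1}$ be the child that belongs to a net
point within $\delta$ of $(\Phi,\pi_i b)$.

The tuples $\Pi_{i+1}b-\Pi_i b$ are mutually orthogonal, and their sum
has norm $O(1)$. Hence for some $i<L$ we have
\[ \|\Pi_{i+1} b-\Pi_i b\|=O(\delta). \]
Fix this $i$, let $(\Phi',b')$ be the net point chosen at $E^i$, and set
$Y:=\Phi'(b')$. Since $gY=\Phi'(gb')$, property (a) gives
\[ \|Y-\Phi(\pi_i b)\|=O(\delta) \quad \text{and} \quad
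\|gY-\Phi(\Pi_i b)\|=O(\delta). \]

The difference $\Phi(b)-\Phi(\Pi_{i+1} b)$ telescopes into $O(1)$ terms
of the form $w \otimes w'$. Here $w=b_l-\Pi_{i+1}b_l$ for some $l$, this
tensor occupies a nonempty set $I$ of factors, and $\|w\|,\|w'\|=O(1)$.
Let $y$ be the corresponding component of $Y$. As $w$ is orthogonal to
$gE^{i+1}$, which contains the $gu_s$, property (c) gives
\[ \la w \otimes w',gy \ra=\la w \otimes w',g\rho_{y,I} \ra=O(\delta). \]
Moreover, $\Phi(\Pi_{i+1}b)$ is within $O(\delta)$ of $\Phi(\Pi_i b)$,
and hence of $gY$. It follows that
\[ \|gY\|^2=\la \Phi(b),gY \ra+O(\delta), \]
and so $\|gY\| \leq \|\Phi(b)\|+O(\delta^{1/2})$. With (b) we conclude
that $\|\Phi(\pi_i b)\| \leq \|\Phi(b)\|+O(\delta^{1/2})$.
\end{proof}

\subsection{Algebras of arrays over a valued field} \label{ssec:Arrays}

Let $K$ be a field and let $\cO$ be a valuation ring of $K$ that
contains $\mathbb{Q}$. By an {\em algebra} $\cT$ we mean a twisted
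commutative algebra over $K$. It consists of a $K$-vector space $\cT_S$
for each finite set $S$, functorial for bijections, and of associative,
commutative, unital products $\cT_S \otimes \cT_{S'} \to \cT_{S \sqcup
S'}$ compatible with bijections. We write $\cT_e$ when
$S=\{1,\ldots,e\}$. Tensor polynomials over $K$ can be evaluated in any
algebra, and they commute with homomorphisms.

An {\em array} on $S$ is a function $\NN^S \to K$, where
$\NN=\{1,2,\ldots\}$. Arrays form an algebra under
$(ab)(v,v')=a(v)b(v')$. For an array $b$ on $S$, a subset $I \subseteq
S$, and $v \in \NN^{S \setminus I}$, the {\em partial evaluation} $b(v)$
is an array on $I$. We say that $b$ {\em has a pivot} if all its entries
are $\cO$-multiples of one of its entries.

In this subsection $\cA \subseteq \cB$ are algebras of arrays, both
closed under partial evaluation, and we assume that every array in $\cB$
has a pivot. We write $\cA^\circ,\cB^\circ$ for the arrays in $\cA,\cB$
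with all entries in $\cO$. For nonempty $S$ set
\[ \cD_S:=\cA_S+\sum_{\emptyset \neq I \subsetneq S} \cB_I\, \cB_{S
\setminus I}, \qquad
\cD_S^\circ:=\cA_S^\circ+\sum_{\emptyset \neq I \subsetneq S}
\cB_I^\circ\, \cB_{S \setminus I}^\circ. \]

\begin{lemma} \label{lm:Pivot}
Every finite-dimensional subspace of $\cB_S$ has a basis $y_1,\ldots,y_m
\in \cB_S^\circ$ for which there are $v_1,\ldots,v_m \in \NN^S$ with
$y_i(v_j)=\delta_{ij}$.
\end{lemma}

\begin{proof}
Divide a nonzero element by its pivot to obtain $y \in \cB_S^\circ$ with
$y(v_1)=1$. By induction, the subspace of elements that vanish at $v_1$
has a basis $y_2,\ldots,y_m$ with points $v_2,\ldots,v_m$ as required.
Set $y_1:=y-\sum_{i \geq 2} y(v_i)y_i$.
\end{proof}

\begin{lemma} \label{lm:Integral}
We have $\cD_S \cap \cB_S^\circ=\cD_S^\circ$.
\end{lemma}

\begin{proof}
Let $\cU$ be a collection of nonempty proper subsets of $S$ that is
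closed under taking nonempty subsets. For $S' \subseteq S$ let
$\cE_{S'}(\cU) \subseteq \cB_{S'}$ be the span of all products $a b_1
\cdots b_l$ with $l \geq 0$, $a \in \cA$, and $b_i \in \cB_{I_i}$ for
sets $I_i \in \cU$. These spaces are closed under products and under
partial evaluation. When $\cU$ contains all nonempty proper subsets,
$\cE_S(\cU)=\cD_S$. We prove by induction on $|\cU|$ that $\cE_S(\cU)
\cap \cB_S^\circ \subseteq \cD_S^\circ$. For $\cU=\emptyset$ the
left-hand side is $\cA_S^\circ$.

Otherwise, take a maximal $I \in \cU$ and set $\cU':=\cU \setminus
\{I\}$. Any $b \in \cE_S(\cU) \cap \cB_S^\circ$ can be written as
\[ b=\sum_{i=1}^m w_i y_i+b', \qquad w_i \in \cB_I,\quad y_i \in \cE_{S
\setminus I}(\cU'),\quad b' \in \cE_S(\cU'). \]
After a change of basis in their span, we may assume that the $y_i$ and
points $v_i \in \NN^{S \setminus I}$ are as in Lemma~\ref{lm:Pivot}.
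Then $b(v_i)=w_i+b'(v_i)$, and therefore
\[ b-\sum_i b(v_i)y_i=b'-\sum_i b'(v_i)y_i. \]
The sum on the left lies in $\cB_I^\circ \cB_{S \setminus I}^\circ
\subseteq \cD_S^\circ$, so the left-hand side lies in $\cB_S^\circ$. The
right-hand side lies in $\cE_S(\cU')$. By induction both lie in
$\cD_S^\circ$, and then so does $b$.
\end{proof}

\begin{example}
The lemma does not preserve the number of terms. Let $u,v \in
\cB_1^\circ$ and let $s \neq 0$ lie in the maximal ideal of $\cO$. Then
$s^{-1}((u+sv)^{\otimes 3}-u^{\otimes 3})$ has entries in $\cO$. It is
given as a sum of two products with coefficients outside $\cO$, and
expanding it gives seven products with coefficients in $\cO$. \hfill
$\clubsuit$
\end{example}

\begin{lemma} \label{lm:Free}
For $e \geq 1$ let $W_e \subseteq \cB_e$ be an $\fS_e$-stable subspace
with $W_e \cap \cD_e=0$, and let $\cA[W]$ be the algebra generated by
$\cA$ and the $W_e$. Let $\cT$ be any algebra. Then a homomorphism $\cA
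\to \cT$ and $\fS_e$-equivariant linear maps $W_e \to \cT_e$ always have
a common extension to a homomorphism $\cA[W] \to \cT$.
\end{lemma}

\begin{proof}
Define $W_I$ for each nonempty finite set $I$ by transport along a
bijection. We must show that the multiplication map
\[ \bigoplus \cA_{S_0} \otimes W_{I_1} \otimes \cdots \otimes W_{I_l}
\to \cB_S \]
is injective, where the sum runs over all $S_0 \subseteq S$ and all
unordered partitions of $S \setminus S_0$ into nonempty blocks
$I_1,\ldots,I_l$. We use induction on $|S|$.

A nonzero element of the kernel has a nonzero component with $l \geq 1$.
Let $I$ be maximal among the blocks of its nonzero components. Write the
element as $\sum_i w_i \otimes \phi_i+\phi$. Here the $w_i \in W_I$ are
linearly independent, the $\phi_i$ lie in the corresponding direct sum
for $S \setminus I$ and are not all zero, and no block in $\phi$
contains $I$. Now multiply out and evaluate at $v \in \NN^{S \setminus
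I}$. Every block of $\phi$ meets $I$ in a proper subset of $I$, so
$\phi(v) \in \cD_I$. Hence $\sum_i \phi_i(v)w_i \in W_I \cap \cD_I=0$.
Thus each $\phi_i$ maps to the zero array, which contradicts the
induction hypothesis.
\end{proof}

\begin{proposition} \label{prop:Generators}
Let $z$ be a finite tuple of elements of $\cB^\circ$ of orders at most
$d$. Then there are $W_e$ as in Lemma~\ref{lm:Free} such that
$z=\Phi(b)$, where $\Phi$ is a tuple of tensor polynomials with
coefficients in $\cO$, and $b$ is a finite tuple of elements of
$\cB^\circ$ of orders in $\{1,\ldots,d\}$, each of which lies in $\cA$
or in some $W_e$.
\end{proposition}

\begin{proof}
We use induction on $d$, and arrange that $W_e=0$ for $e>d$. For $d=0$
the entries of $z$ are constants from $\cO$. For $d \geq 1$, let $M$ be
the $\cO[\fS_d]$-submodule of $\cB_d^\circ/\cD_d^\circ$ generated by the
entries of $z$ of order $d$. By Lemma~\ref{lm:Integral}, $M$ embeds into
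the vector space $\cB_d/\cD_d$. So $M$ is a finitely generated
torsion-free module over a valuation ring, and hence free. Choose an
$\cO$-linear lift $M \to \cB_d^\circ$ and make it equivariant by
averaging over $\fS_d$. Let $W_d$ be the $K$-span of its image. A basis
of $M$ is linearly independent in $\cB_d/\cD_d$, so $W_d \cap \cD_d=0$.

Each entry of $z$ of order $d$ is now the sum of an element of $W_d \cap
\cB_d^\circ$, an element of $\cA_d^\circ$, and finitely many products of
elements of $\cB^\circ$ of smaller order. Apply the induction hypothesis
to these factors together with the remaining entries of $z$.
\end{proof}

\subsection{Evaluation at random covectors} \label{ssec:Evaluation}

Let $y$ be a finite tuple of tensors over $U$, and let
$h=(h_1,h_2,\ldots)$ be a sequence in $U^*$. For $j \geq 0$ consider the
tensors that arise from an entry of $y$ by evaluating some of its
factors, possibly none, at covectors among $h_1,\ldots,h_j$. Let
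$L^j(y,h) \subseteq \bigoplus_e U^{\otimes e}$ be the span of all
permuted tensor products of at most $j+1$ such tensors.

The spaces $L^j(y,h)$ are graded, they increase with $j$, and their
union is closed under tensor products. Each $L^j(y,h)$ is stable under
permutations and under evaluation at $h_1,\ldots,h_j$. Its dimension and
the orders that occur in it are bounded in terms of $j$ and the list of
orders in $y$. For $a \in U^{\otimes e}$ and $v \in \NN^e$ we write
$a(v)$ for the value of $a$ at $(h_{v_1},\ldots,h_{v_e})$.

\begin{lemma} \label{lm:Evaluation}
There are constants $N_j$ and $C_{j,N}$, depending only on their indices
and on the list of orders in $y$, with the following property. If the
$h_i$ are independent standard complex Gaussian covectors, then with
probability at least $1/2$ we have, for all $j \geq 0$ and all $a \in
L^j(y,h)$ of any order $e$:
\begin{enumerate}
\item $|a(v)| \leq C_{j,N}\|a\|$ for all $N \geq 1$ and all $v \in
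\{j+1,\ldots,j+N\}^e$; and
\item $\|a\| \leq 2|a(v)|$ for some $v \in \{j+1,\ldots,j+N_j\}^e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on $h_1,\ldots,h_j$; this fixes $L^j(y,h)$. The map
$\gamma:=N^{-1/2}(h_{j+1},\ldots,h_{j+N})$ is a sketch $U \to \CC^N$,
and $\|\gamma a\|^2$ is the average of $|a(v)|^2$ over $v \in
\{j+1,\ldots,j+N\}^e$. By Lemma~\ref{lm:Sketch}(1), applied to an
orthonormal basis, and Markov's inequality, we can choose $C_{j,N}$ such
that (1) fails for $(j,N)$ with probability at most $2^{-j-N-3}$. By
Lemma~\ref{lm:Sketch}(2) and \eqref{eq:Iso}, we can choose $N_j$ such
that (2) fails for $j$ with probability at most $2^{-j-3}$. These
probabilities add up to $1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Relative}}

If $(p,q) \in Z(V)$, then $(gp,gq) \in Z(\CC^n)$. So by
Lemma~\ref{lm:Sketch}(2), for large $n$ the upper bound fails with
probability at most $\frac{1}{2}\exp(-n^c)$. It suffices to prove the
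same for the lower bound.

Assume that this is false. Then for each $k \in \NN$ there are $n \geq
k$, $Z$, $V$, and $p$ for which the event
\begin{equation} \label{eq:Bad} \tag{$**$}
\mu_Z(gp)<(1-n^{-c})\mu_Z(p)
\end{equation}
has probability greater than $\frac{1}{2}\exp(-n^c)$. We suppress the
index $k$, and we may discard finitely many values of it. The tensor
polynomials of degree at most $D$ span a finite-dimensional space, so we
may define each $Z$ by a tuple $F$ in which only the coefficients depend
on $k$.

\subsubsection*{Choosing the sketch and the covectors}
Let $h_1,h_2,\ldots$ be independent standard Gaussian covectors on
$\CC^n$, independent of $g$. Write $hg$ for the sequence of covectors
$h_i \circ g$ on $V$, and set
\[ A^j:=L^j(p,hg). \]
Choose $r_j>j$, independent of $k$, with $\dim A^j \leq r_j$. For $j
\leq n/2$, the common kernel $U_j$ of $h_1,\ldots,h_j$ almost surely has
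dimension $n-j$. Let $R_j:\CC^n \to U_j$ be $\sqrt{n/(n-j)}$ times the
orthogonal projection. Conditionally on $h$, the map $R_j g:V \to U_j$
is a sketch. It is independent of $h_1 \circ g,\ldots,h_j \circ g$, and
hence of $A^j$.

Call $(g,h)$ {\em $j$-good} if $R_j g$ is injective on $A^j$ and is
$(A^j,r_j,\eta_j)$-reversible. In the latter condition only the parts of
$A^j$ of orders $1,\ldots,d$ are used, and
$\eta_j:=C(d,r_j)(n-j)^{-1/(200d)}$. This is a semialgebraic condition
on $g,h_1,\ldots,h_j$, so it is measurable. Suppose that $n$ is large in
terms of $j$. Then, for fixed $A^j$, injectivity has positive
probability by \eqref{eq:Iso}. Being a Zariski-open condition on $R_j
g$, it has probability $1$. So by Proposition~\ref{prop:Back}, the pair
$(g,h)$ fails to be $j$-good with probability at most
$\exp(-(n/2)^{1/(9d)})$.

Consequently there are integers $J_k \leq n/2$ that tend to infinity
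with $k$, such that with probability at least
$1-\frac{1}{8}\exp(-n^c)$ the pair $(g,h)$ is $j$-good for all $j \leq
J_k$. By Fubini's theorem we can fix a $g$ satisfying \eqref{eq:Bad} for
which this holds with probability at least $3/4$ over $h$. By
\eqref{eq:Bad} there are a real number $t$ and a $z \in Q(\CC^n)$ with
\[ 0<t \leq \mu_Z(p), \qquad \|z\| \leq 1-n^{-c}, \qquad F(gp,tz)=0. \]
Now that $g$ and $z$ are fixed, we apply Lemma~\ref{lm:Evaluation} to
the tuple $(gp,z)$. We can then fix an $h$ such that $(g,h)$ is $j$-good
for all $j \leq J_k$, and such that both conclusions of that lemma hold
for the spaces
\[ B^j:=L^j((gp,z),h). \]
Note that $gA^j=L^j(gp,h) \subseteq B^j$.

\subsubsection*{Passing to the ultraproduct}
Fix a nonprincipal ultrafilter on the set of indices $k$; ``almost all''
refers to this ultrafilter. Let $K$ be the ultrapower of $\CC$, and let
$\cO \subseteq K$ consist of the classes of bounded sequences. This is a
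valuation ring of $K$ that contains $\CC$. The ultraproducts of the
spaces $V^{\otimes S}$ form an algebra $\cT$ over $K$.

Let $\cB$ be the union over $j$ of the ultraproducts of the $B^j$, and
let $\cA \subseteq \cB$ be the union over $j$ of the ultraproducts of
the $gA^j$. Both are algebras, and both are closed under evaluation at
each $h_i$. For each $j$ and almost all $k$, the map $g$ is injective on
$A^j$. Inverting $g$ therefore gives a homomorphism
\[ g^{-1}:\cA \to \cT \quad \text{with} \quad g^{-1}(gp)=p. \]

To $b \in \cB_e$ we assign the array $v \mapsto b(v)$. This assignment
respects products, permutations, and partial evaluation. By
Lemma~\ref{lm:Evaluation}(2) it is injective, so we regard $\cA$ and
$\cB$ as algebras of arrays. We need three facts.
\begin{itemize}
\item Every element of $\cB^\circ$ is represented by a sequence of
tensors of bounded norm. This is again Lemma~\ref{lm:Evaluation}(2).
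\item The entries of $z$ lie in $\cB^\circ$. This is
Lemma~\ref{lm:Evaluation}(1) for $j=0$.
\item Every $b \in \cB$ has a pivot. Indeed, let $b$ lie in the
ultraproduct of the $B^j$. Among the finitely many partial evaluations
of $b$ at indices at most $j$, including $b$ itself, let $b'$ have the
largest norm for almost all $k$. Every entry of $b$ arises from one of
these partial evaluations by evaluating at indices greater than $j$. So
by Lemma~\ref{lm:Evaluation}(1), every entry of $b$ lies in $\cO\|b'\|$.
By Lemma~\ref{lm:Evaluation}(2), $\|b'\|$ is an $\cO$-multiple of an
entry of $b'$, which is also an entry of $b$.
\end{itemize}

\subsubsection*{The contradiction}
Proposition~\ref{prop:Generators} now applies, and gives spaces $W_e$
and an identity $z=\Phi(b)$. Here $b$ is a finite tuple in $\cB^\circ$
and $\Phi$ has coefficients in $\cO$. Fix $j$ so large that the entries
of $b$ that lie in $\cA$ lie in the ultraproduct of the $gA^j$, and that
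$(\Phi,R_j b)$ is an $r_j$-bounded expression for almost all $k$. The
latter is possible because $r_j \to \infty$, while for fixed $j$ the
norm of $R_j$ is $1+O(1/n)$. For almost all $k$, reversibility supplies
equivariant linear maps $\pi$ with
\[ \pi(R_j ga)=a \ \text{ for } a \in A^j \text{ of order } 1,\ldots,d,
\qquad \|\Phi(\pi R_j b)\| \leq \|\Phi(R_j b)\|+\eta_j. \]

By Lemma~\ref{lm:Free} there is a homomorphism $\theta:\cA[W] \to \cT$
that equals $g^{-1}$ on $\cA$ and $\pi R_j$ on each $W_e$. By the first
property of $\pi$, the equality $\theta(b_l)=\pi R_j b_l$ holds for all
entries $b_l$ of $b$, including those in $\cA$. Hence
$z':=\theta(z)=\Phi(\pi R_j b)$. Since $\Phi(R_j b)=R_j z$, we obtain,
for almost all $k$,
\[ \|z'\| \leq \|R_j z\|+\eta_j \leq
(1+O(1/n))(1-n^{-c})+O(n^{-1/(200d)})<1. \]
The implied constants do not depend on $k$, and the last step uses
$c<1/(200d)$ and $n \geq k$. On the other hand, $\theta$ is a $K$-linear
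homomorphism, so
\[ F(p,tz')=\theta(F(gp,tz))=0. \]
For almost all $k$ we thus have $(p,tz') \in Z(V)$, and so $\mu_Z(p)
\leq t\|z'\|<t \leq \mu_Z(p)$. This contradiction proves
Theorem~\ref{thm:Relative} and, with Lemma~\ref{lm:Equations}, also
Theorem~\ref{thm:Main}. \hfill $\square$

\begin{remark}
It matters that the sketch is complex. If $g$ has real Gaussian entries,
then the unit tensor $\omega$ of Example~\ref{ex:Running} is mapped to a
tensor of norm about $\sqrt{N/n}$, so that even the upper bound fails.
\end{remark}

\subsection{Comments on the proof} \label{ssec:Comments}

Passing to an ultraproduct, and proving by means of derivatives that a
large algebra is free, is the method of Erman--Sam--Snowden \cite{ESS}.
The analogous structure of infinite tensors is developed in
\cite{BDES1}. Lemma~\ref{lm:Free} is a relative version of that
argument. Over a field it would only give information about exact
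membership. What makes it see distances is Lemma~\ref{lm:Integral},
which allows us to choose the free generators over the valuation ring.
For matrices, the proof of that lemma is Gaussian elimination with
complete pivoting, in the spirit of pseudoskeleton approximation
\cite{GTZ}.

Lemma~\ref{lm:Sketch} is a complex analogue of the dimension reduction
for Gaussian polynomials in \cite{GKR}. The energy increment in
Proposition~\ref{prop:Back} follows the weak regularity lemma of
Frieze--Kannan \cite{FK}. Decompositions of Gaussian polynomials into
boundedly many nearly independent ones, which are related to
Proposition~\ref{prop:Generators}, were found by Kane \cite{Kane} and
De--Servedio \cite{DS}. Draisma's theorem is used once, in
Lemma~\ref{lm:Equations}.

\subsection{Open problems}

Our proof gives no bound on $n_0$, and hence none on the constants in
the corollaries.

\begin{question}
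Let $X$ be the closure of the set of tensors of order $d$ and partition
rank at most $r$. For fixed $d$, can the threshold $n_0$ in
Theorem~\ref{thm:Main} and the constant $C$ in Corollary~\ref{cor:Test}
be taken polynomial in $r$?
\end{question}

Draisma's theorem might also be strengthened in a different direction.
He asks in \cite{Draisma} whether ascending chains of arbitrary stable
ideals in the coordinate ring of $P$ stabilise. This fails in positive
characteristic \cite{Ganapathy}. In characteristic zero it is open to
our knowledge, see \cite{CDS}, and the present paper does not settle it.

\begin{thebibliography}{99}

\bibitem{AN} A.~Andoni and H.~L.~Nguyen, \emph{Eigenvalues of a matrix
in the streaming model}, Proc. SODA 2013.

\bibitem{BDES1} A.~Bik, J.~Draisma, R.~H.~Eggermont, and A.~Snowden,
\emph{The geometry of polynomial representations}, arXiv:2105.12621.

\bibitem{BDES2} A.~Bik, J.~Draisma, R.~H.~Eggermont, and A.~Snowden,
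\emph{Uniformity for limits of tensors}, preprint, 2023.

\bibitem{BDR} A.~Blatter, J.~Draisma, and F.~Rupniewski, \emph{A tensor
restriction theorem over finite fields}, preprint, 2022.

\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F.~Roy, \emph{Real algebraic
geometry}, Springer, 1998.

\bibitem{BC} J.~Bri\"et and D.~Castro-Silva, \emph{Random restrictions
of high-rank tensors and polynomial maps}, Discrete Anal. (2024).

\bibitem{Chirka} E.~M.~Chirka, \emph{Complex analytic sets}, Kluwer,
1989.

\bibitem{CDS} C.~H.~Chiu, A.~Danelon, and A.~Snowden, \emph{The singular
locus of a GL-variety}, arXiv:2605.30726.

\bibitem{DS} A.~De and R.~A.~Servedio, \emph{Efficient deterministic
approximate counting for low-degree polynomial threshold functions},
Proc. STOC 2014.

\bibitem{Draisma} J.~Draisma, \emph{Topological Noetherianity of
polynomial functors}, J. Amer. Math. Soc. \textbf{32} (2019), 691--707.

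\bibitem{ESS} D.~Erman, S.~V~Sam, and A.~Snowden, \emph{Big polynomial
rings and Stillman's conjecture}, Invent. Math. \textbf{218} (2019),
413--439.

\bibitem{FK} A.~Frieze and R.~Kannan, \emph{Quick approximation to
matrices and applications}, Combinatorica \textbf{19} (1999), 175--220.

\bibitem{Ganapathy} K.~Ganapathy, \emph{Ideal-theoretic
non-noetherianity of polynomial functors in positive characteristic},
arXiv:2506.15134.

\bibitem{GKZ} I.~M.~Gelfand, M.~M.~Kapranov, and A.~V.~Zelevinsky,
\emph{Discriminants, resultants, and multidimensional determinants},
Birkh\"auser, 1994.

\bibitem{GKR} B.~Ghazi, P.~Kamath, and P.~Raghavendra, \emph{Dimension
reduction for polynomials over Gaussian space and applications}, Proc.
CCC 2018.

\bibitem{GTZ} S.~A.~Goreinov, E.~E.~Tyrtyshnikov, and
N.~L.~Zamarashkin, \emph{A theory of pseudoskeleton approximations},
Linear Algebra Appl. \textbf{261} (1997), 1--21.

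\bibitem{HM} A.~W.~Harrow and A.~Montanaro, \emph{Testing product
states, quantum Merlin--Arthur games and tensor optimization}, J. ACM
\textbf{60} (2013), Art.~3.

\bibitem{Janson} S.~Janson, \emph{Gaussian Hilbert spaces}, Cambridge
University Press, 1997.

\bibitem{JL} W.~B.~Johnson and J.~Lindenstrauss, \emph{Extensions of
Lipschitz mappings into a Hilbert space}, Contemp. Math. \textbf{26}
(1984), 189--206.

\bibitem{Kane} D.~Kane, \emph{A structure theorem for poorly
anticoncentrated polynomials of Gaussians and applications to the study
of polynomial threshold functions}, Ann. Probab. \textbf{45} (2017),
1612--1679.

\bibitem{LL} B.~Lovitz and A.~Lowe, \emph{Nearly tight bounds for
testing tree tensor network states}, preprint, 2024.

\bibitem{OW} R.~O'Donnell and J.~Wright, \emph{Quantum spectrum
testing}, Proc. STOC 2015.

\bibitem{SW} M.~Soleimanifar and J.~Wright, \emph{Testing matrix product
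states}, Proc. SODA 2022.

\bibitem{SWZ} Z.~Song, D.~P.~Woodruff, and P.~Zhong, \emph{Relative
error tensor low rank approximation}, Proc. SODA 2019.

\end{thebibliography}

\end{document}
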